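\documentclass{amsart}
\usepackage[a4paper,centering,textwidth=145mm,textheight=195mm]{geometry}
\usepackage{amssymb}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\PP{\mathbb{P}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\ls}[1]{(\!(#1)\!)}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{ques}{Question}
\newtheorem*{thmB}{Theorem B}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[prop]{Notation}

\title[Rationally connected threefolds over $\C(x,y)$]{Zero-cycles and
$R$-equivalence on rationally connected threefolds over $\C(x,y)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We exhibit smooth projective rationally connected threefolds over
$\C(x,y)$ whose Chow group of zero-cycles of degree zero is infinite,
and others with uncountably many $R$-equivalence classes of rational
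points. In both cases the threefold can be taken geometrically
rational, or a smooth quartic. This settles in the negative the
finiteness question for these two invariants over function fields of
complex surfaces. The proofs combine refined specialization maps with a
theorem of Diaz on Chow groups modulo~$2$.
\end{abstract}
\maketitle

Let $X$ be a smooth projective, geometrically rationally connected
variety over a field $F$ of characteristic zero. The group
$A_0(X)\subset\CH_0(X)$ of zero-cycles of degree zero has finite
exponent (see \cite{CT05}), and one would like to know over which fields
it is finite; see \cite[\S11]{CT11} and \cite[\S1.6]{Wittenberg}.
Colliot-Th\'el\`ene \cite{CT83} proved finiteness for geometrically
rational surfaces over local and global fields. Over fields of
dimension one containing $\C$, the known results say that $A_0(X)=0$.
They are due to Pirutka \cite{Pirutka} for rationally simply connected
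varieties over $\C(t)$, and to the recent preprint \cite{IHC}, which
builds on work of Tian \cite{Tian}, for $F=\C\ls t$. With two variables
the situation is different:

\begin{thmA}
  Let $(\lambda_1,\lambda_2,\lambda_3)\in\C^3$ be very general, and set
  $f_i(t)=t(t-1)(t-\lambda_i)$ and $q_i(s,t)=t^4f_i(s/t)$. Let $X$ be
  one of the following threefolds over $\C(x,y)$:
  \begin{enumerate}
  \item[(a)] a smooth projective model of the conic bundle
    $w^2-yz^2=f_1(u_1)f_2(u_2)f_3(x)$;
  \item[(b)] the smooth quartic
    $yX_0^4=q_1(X_1,X_2)-f_3(x)\,q_2(X_3,X_4)$ in $\PP^4$.
  \end{enumerate}
  Then $A_0(X_F)$ is infinite for every field $F$ with
  $\C(x,y)\subset F\subset\C(x)\ls y$.
\end{thmA}

The threefold in (a) becomes rational over $F(\sqrt y)$, so its group
$A_0$ is an infinite vector space over $\Z/2\Z$.

The other classical invariant of $X$ is the set $X(F)/R$ of rational
points modulo $R$-equivalence. This relation is generated by the pairs
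$\psi(0),\psi(\infty)$, where $\psi\colon\PP^1_F\to X$ is a morphism.
Koll\'ar \cite{Kollar99} showed that $X(F)/R$ is finite when $F$ is a
local field. When $F$ is the function field of a complex surface,
Colliot-Th\'el\`ene, Gille and Parimala \cite{CGP} showed that $G(F)/R$
is finite for connected linear groups $G$, under a restriction on
factors of type $E_8$. This leaves the following case of the finiteness
problems discussed in \cite[\S\S10--11]{CT11}, which to our knowledge
was open.

\begin{ques}
  Let $X$ be a smooth projective rationally connected variety over the
  function field $F$ of a complex surface. Are $A_0(X)$ and $X(F)/R$
  finite?
\end{ques}

The closest earlier counterexamples are Koll\'ar's quartics over
$\Q(t)$ with infinitely many $R$-equivalence classes \cite{Kollar04}.
They specialize to a sum of many squares, and so depend on the residue
field being formally real. Theorem~A answers the first half of the
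question, and the next result answers the second.

\begin{thmB}
  Let $f$ and $h$ be complex ternary forms defining smooth plane curves
  of degrees $6$ and $4$. Let $X$ be one of the following smooth
  projective threefolds over $\C(x,y)$:
  \begin{enumerate}
  \item[(a)] the geometrically rational conic bundle
    $a^2-yb^2=xf(U_0,U_1,U_2)c^2$ over $\PP^2$, where the fibre
    coordinates $a,b,c$ have weights $3,3,0$;
  \item[(b)] the quartic $xX_0^4+yX_1^4=h(X_2,X_3,X_4)$ in $\PP^4$.
  \end{enumerate}
  Then $X(F)/R$ is uncountable for every field $F$ with
  $\C(x,y)\subset F\subset\C\ls x\ls y$.
\end{thmB}

Both theorems apply to $\C\ls y(x)$ and to the fraction field of
$\C[[t_1,t_2]]$. They also apply to the function field $F$ of any
complex variety of dimension $n\geq2$. Indeed, take local parameters
$t_1,\dots,t_n$ at a smooth point, and send them to
$y,xy,\theta_3,\dots,\theta_n$, where the $\theta_j\in y\C[[y]]$ are
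algebraically independent over $\C(x,y)$. This embeds $F$ in
$\C(x)\ls y$, and the image contains $x$ and $y$. We obtain nothing
over fields finitely generated over $\Q$ as regards $A_0$, nor over
$\C(t)$.

\section*{Proofs}

For an abelian group $M$ and an integer $m$, we write $M/m$ for $M/mM$.

\begin{notation}
  \label{not:1}
  Keep the notation of Theorem~A, and let $E_i$ be the elliptic curve
  $w_i^2=f_i(u_i)$, with $u_3=x$. Consider the smooth affine complex
  threefolds
  \[
    T_a\colon\ w^2=f_1(u_1)f_2(u_2)f_3(x)\neq0,\qquad
    T_b\colon\ t^4f_1(u_1)=f_2(u_2)f_3(x)\neq0.
  \]
  The formula $w=t^2f_1(u_1)$ defines an \'etale double cover
  $T_b\to T_a$. Let $D_a$ and $D_b$ be the generic fibres of the
  projections of $T_a$ and $T_b$ to the $x$-line. They are smooth
  surfaces over $\C(x)$.
\end{notation}

We need two results from the literature. The first is
\cite[Th.~1.1]{Diaz}. It extends work of Schoen \cite{Schoen} and Totaro
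\cite{Totaro}, and goes back to the method of Bloch and Esnault
\cite{BE}, who detect cohomology classes modulo $p$ by reduction to
characteristic $p$. The second follows from the Merkurjev--Suslin
theorem; see \cite[\S18]{MS} and \cite{CSS}.

\begin{prop}
  \label{prop:known}
  \emph{(i)} For very general $E_1,E_2,E_3$, the group
  $\CH^2(E_1\times E_2\times E_3)/2$ is infinite.

  \emph{(ii)} For every smooth complex variety $T$ and every $m\geq1$,
  the $m$-torsion subgroup of $\CH^2(T)$ is finite.
\end{prop}

Standard arguments carry part (i) over to our surfaces.

\begin{prop}
  \label{prop:surfaces}
  The groups $\CH_0(D_a)/2$ and $\CH_0(D_b)/2$ are infinite.
\end{prop}

\begin{proof}
  The Picard group of a smooth projective complex variety is an
  extension of a finitely generated group by a divisible group. By
  resolution of singularities and the localization sequence, it follows
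  that $\CH_0(Z)/2$ and $\CH_1(Z)/2$ are finite for every complex
  variety $Z$ of dimension at most $2$, possibly singular or reducible.
  In particular, for a threefold, finiteness of $\CH_1/2$ is unaffected
  by passing to a dense open subset.

  Let $T$ be $T_a$ or $T_b$, and let $q\colon T\to T_a$ be the identity
  or the double cover. We first show that $\CH_1(T)/2$ is infinite. Let
  $Y\subset E_1\times E_2\times E_3$ be the affine open set
  $w_1w_2w_3\neq0$, and put $M=\CH_1(Y)$. By
  Proposition~\ref{prop:known}(i), $M/2$ is infinite. The involutions
  $\iota_j\colon w_j\mapsto-w_j$ generate a group of order $8$ acting
  freely on $Y$. If $H$ is the subgroup of even products of the
  $\iota_j$, then $Y/H=T_a$, with $w=w_1w_2w_3$. Write
  $p\colon Y\to T_a$ and $p_j\colon Y\to Y/\iota_j$ for the quotient
  maps. In the group ring,
  \[
    8=\sum_{\varepsilon\in\{\pm1\}^3}\ \prod_{j=1}^3
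    (1+\varepsilon_j\iota_j).
  \]
  A term with $\varepsilon_j=1$ is a multiple of
  $1+\iota_j=p_j^*p_{j*}$. The one remaining term is
  $(\sum_{g\in H}g)(1-\iota_1)=p^*p_*(1-\iota_1)$. Since
  $2\CH_1(T_a)\subset q_*\CH_1(T)$, the subgroup
  \[
    N=p^*q_*\CH_1(T)+\sum_{j=1}^3p_j^*\CH_1(Y/\iota_j)
  \]
  of $M$ contains $16M$. Each $Y/\iota_j$ is open in the product of
  $\A^1$ and a surface, so $\CH_1(Y/\iota_j)/2$ is finite. If
  $\CH_1(T)/2$ were finite, then $N/2$, and hence $N/32$, would be
  finite. The group $16M/32M$ is a subquotient of $N/32$, so it would be
  finite too. But multiplication by $16$ maps $M/2$ onto $16M/32M$, and
  the kernel is finite by Proposition~\ref{prop:known}(ii). This
  contradicts the fact that $M/2$ is infinite.

  The group $\CH_0$ of the generic fibre of $T$ is the quotient of
  $\CH_1(T)$ by the subgroup generated by the curves in closed fibres.
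  It remains to see that this subgroup is finite modulo $2$. Let $C$ be
  the affine curve $r^4=f_3(x)\neq0$. Dividing $w$ by $r^2$, or $t$ by
  $r$, identifies the base change of $T$ to $C$ with $S\times C$ for a
  complex surface $S$. The finite map $S\times C\to T$ sends each
  $S\times\{c\}$ isomorphically onto a closed fibre, and all closed
  fibres are obtained in this way. The subgroup in question is
  therefore a quotient of $\CH_1(S)\otimes\CH_0(C)$, which is finite
  modulo $2$.
\end{proof}

Theorem~A rests on the next proposition. It refines Fulton's
specialization map \cite[\S20.3]{Fulton} by keeping track, modulo $m$,
of the locus to which points specialize.

\begin{prop}
  \label{prop:main}
  Let $K$ be a field of characteristic zero, let $m\geq2$, and let
  $\varphi\in K[t_1,\dots,t_n]$ be an absolutely irreducible polynomial.
  Let $D$ be a smooth open subvariety of the hypersurface $\varphi=0$ in
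  $\A^n_K$, and let $X$ be a smooth projective model over $K(y)$ of the
  affine variety
  \[
    V\colon\quad yz^m=\varphi(t_1,\dots,t_n).
  \]
  For every field $F$ with $K(y)\subset F\subset K\ls y$, the group
  $\CH_0(X_F)$ maps onto the quotient of $\CH_0(D)/m$ by a cyclic
  subgroup.
\end{prop}

\begin{proof}
  Put $R=K[[y]]$ and $L=K\ls y$. Let $\overline V$ be the closure of $V$
  in $\PP^n\times\PP^1$, and let $\pi\colon\overline V\to\PP^n$ be the
  projection. As $V$ is finite over $\A^n$, we have $\pi^{-1}(\A^n)=V$.
  Let $U\subset\A^n_K$ be the open set $\varphi\neq0$, and let
  $B=\PP^n_K\setminus U$ be the support of $\divi(\varphi)$.
  Intersection with the Cartier divisor $\divi(\varphi)$ defines a
  homomorphism $\CH_1(\PP^n_K)\to\CH_0(B)$ by
  \cite[Cor.~2.4.1]{Fulton}. Let $\eta$ be the image of the class of a
  line. For every integral curve $C\subset\PP^n_K$ not contained in $B$,
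  we then have
  \begin{equation}
    \label{eq:curve}
    \divi(\varphi|_C)=\deg(C)\,\eta\qquad\text{in $\CH_0(B)$.}
  \end{equation}

  Let $\mathcal O$ be a discrete valuation ring dominating $R$. A point
  of $\overline V$ with values in the fraction field of $\mathcal O$
  projects to a point of $\PP^n(\mathcal O)$, and so has a reduction in
  $\PP^n_K$. If this reduction lies in $U$, then the point lies in $V$
  and $\varphi(t)$ is a unit. The equation of $V$ thus shows:
  \begin{equation}
    \label{eq:div}
    \text{if the reduction is not in $B$, the valuation of $y$ is
    divisible by $m$.}
  \end{equation}
  Now let $P$ be a closed point of $\overline V_L$. The field $L(P)$ is
  complete, with ramification index $e$ over $L$ and residue field
  $\kappa$, say. If $\overline P\in\PP^n_K$ is the reduction of $P$, set
  \[
    s(P)=e\,[\kappa:K(\overline P)]\,\overline P,
  \]
  and extend $s$ linearly to zero-cycles. Let $s_B$ be the part of $s$
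  supported on $B$. By \eqref{eq:div}, $s\equiv s_B\bmod m$. We claim
  that $s_B$ induces a homomorphism
  \begin{equation}
    \label{eq:sp}
    \CH_0(\overline V_L)\longrightarrow\CH_0(B)/(m\CH_0(B)+\Z\eta).
  \end{equation}

  Let $\gamma\colon\Gamma\to\overline V_L$ be the normalization of an
  integral curve, and let $g\in L(\Gamma)^\times$. By resolution of
  two-dimensional schemes \cite{Lipman}, $\Gamma$ has a regular proper
  flat model $\mathcal S$ over $R$ on which $\pi\gamma$ extends to a
  morphism $\rho\colon\mathcal S\to\PP^n_R$. Write
  \[
    \divi_{\mathcal S}(y)=\sum_ie_iS_i,\qquad
    \divi_{\mathcal S}(g)=H+\sum_ja_jS_j,
  \]
  where the $S_i$ are the components of the special fibre and $H$ is
  horizontal. For two divisors on $\mathcal S$ without common component,
  a dot denotes their intersection zero-cycle. For any divisor $A$, the
  class $A\cdot S_i\in\CH_0(S_i)$ is that of the line bundle
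  $\mathcal O(A)|_{S_i}$. Passing to the normalizations of the
  components of $H$, and using the formula $ef=\text{degree}$ for
  extensions of complete discretely valued fields, we find
  \[
    s(\gamma_*\divi g)=\rho_*\bigl(\divi_{\mathcal S}(y)\cdot H\bigr).
  \]
  Let $I$ be the set of indices $i$ with $\rho(S_i)\subset B$, and put
  $Z=\sum_{i\in I}e_iS_i$. Applying \eqref{eq:div} at the generic points
  of the other components gives $\divi_{\mathcal S}(y)=Z+mZ'$ for some
  divisor $Z'$. Hence
  \[
    s_B(\gamma_*\divi g)\equiv\rho_*(Z\cdot H)\bmod m
  \]
  as cycles on $B$. Since $\divi_{\mathcal S}(g)$ is principal,
  $H\cdot S_i=-\sum_ja_j\,S_j\cdot S_i$ in $\CH_0(S_i)$. Multiply by
  $e_i$ and sum over $i\in I$. By symmetry of the intersection of
  distinct components, we get
  \[
    Z\cdot H=-\sum_ja_j\,Z\cdot S_j\qquad\text{in $\CH_0(|Z|)$.}
  \]
  It is therefore enough to show that each $\rho_*(Z\cdot S_j)$ lies in
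  $m\CH_0(B)+\Z\eta$.

  If $j\in I$, then $Z\cdot S_j=-m\,Z'\cdot S_j$ in $\CH_0(S_j)$, and
  $\rho(S_j)\subset B$, so the assertion holds. Suppose $j\notin I$.
  Then the generic point of $\Gamma$ maps to $V$, and the functions $z$
  and $\rho^*\varphi=yz^m$ are nonzero on $\Gamma$. Thus
  $\divi_{\mathcal S}(\rho^*\varphi)\equiv Z\bmod m$. Neither of these
  two divisors contains $S_j$, so
  \[
    Z\cdot S_j\equiv\divi\bigl((\rho^*\varphi)|_{S_j}\bigr)\bmod m
  \]
  as cycles on $S_j$, both supported over $B$. The push-forward of the
  right side is zero if $\rho(S_j)$ is a point. It is a multiple of
  $\divi(\varphi|_C)$ if $\rho(S_j)$ is a curve $C$. By
  \eqref{eq:curve}, this proves the claim.

  The group $\CH_0$ is a birational invariant of smooth projective
  varieties \cite[Ex.~16.1.11]{Fulton}. We may thus assume that $X$ is a
  resolution of $\overline V$ which is an isomorphism over the smooth
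  locus. Compose the natural map $\CH_0(X_F)\to\CH_0(\overline V_L)$
  with \eqref{eq:sp}, and restrict to the open subset $D$ of $B$. We
  obtain a homomorphism from $\CH_0(X_F)$ to the quotient of
  $\CH_0(D)/m$ by the image of $\Z\eta$. Setting $z=0$ embeds $D_F$ in
  the smooth locus of $V_F$, hence in $X_F$. For a closed point $Q$ of
  $D$, the extension $L\otimes_KK(Q)$ of $L$ is unramified with residue
  field $K(Q)$, so the point $Q_F$ is sent to $Q$. The homomorphism is
  therefore surjective.
\end{proof}

\begin{proof}[Proof of Theorem~A]
  We apply Proposition~\ref{prop:main} with $K=\C(x)$. In case (a), take
  $m=2$, $\varphi=w^2-f_1(u_1)f_2(u_2)f_3(x)$ and $D=D_a$. In case (b),
  the quartic is smooth because $q_1$ and $q_2$ have no repeated factor.
  On the chart $X_4=1$, take $m=4$ and
  \[
    \varphi=q_1(t_1,t_2)-f_3(x)\,q_2(t_3,1).
  \]
  The substitution $u_1=t_1/t_2$, $t=t_2$, $u_2=t_3$ identifies $D_b$
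  with the open subset $q_1(t_1,t_2)\neq0$ of the surface $\varphi=0$,
  and we take $D=D_b$. In both cases Proposition~\ref{prop:surfaces}
  shows that $\CH_0(X_F)/2$ is infinite. Since $\CH_0(X_F)/A_0(X_F)$ is
  cyclic, $A_0(X_F)$ is infinite.
\end{proof}

For Theorem~B we specialize along a valuation of rank two. The argument
is an equivariant form of the specialization of $R$-equivalence (see
\cite{Kollar04}), in the spirit of the fixed point method of \cite{RY}.

\begin{notation}
  \label{not:2}
  Let $m\geq2$, and put
  \[
    L=\C\ls x\ls y,\qquad L'=\C\ls{x^{1/m}}\ls{y^{1/m}}.
  \]
  The natural valuation $v$ on these fields has residue field $\C$ and
  value groups $\Lambda=\Z^2$ and $\Lambda'=\frac1m\Z^2$, ordered
  lexicographically. The Galois group of $L'/L$ is
  $G=\mu_m\times\mu_m$, which we identify with the character group of
  $\Lambda'/\Lambda$. Let $W$ be a smooth projective complex variety on
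  which $G$ acts, and let
  \[
    X=\bigl(W\times\Spec\C(x^{1/m},y^{1/m})\bigr)/G
  \]
  be its twist over $\C(x,y)$. Then $X(L)=W(L')^G$, so every point of
  $X(L)$ has a reduction in $W^G(\C)$. Each $P\in W^G(\C)$ defines a
  $\C(x,y)$-point of $X$ with reduction $P$.
\end{notation}

\begin{prop}
  \label{prop:R}
  Let $P\in W^G(\C)$. Suppose that no rational curve in $W$ through $P$
  is fixed pointwise by a nontrivial element of $G$. Then the set of
  points of $X(L)$ with reduction $P$ is a union of $R$-equivalence
  classes.
\end{prop}

\begin{proof}
  Let $\psi\colon\PP^1_L\to X_L$ be a morphism such that $\psi(0)$ has
  reduction $P$. We must show that $\psi(\infty)$ has reduction $P$.
  Embed $W$ equivariantly in $\PP(E)$, where $E$ is a complex
  representation of $G$. Over $L'$, the morphism $\psi$ is given by a
  polynomial
  \[
    a(\tau)=\sum_{k=0}^da_k\tau^k,\qquad a_k\in E\otimes L',\quad
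    a_0\neq0,\quad a_d\neq0,
  \]
  whose coordinates have no common factor. It is unique up to a scalar,
  so by Hilbert's Theorem~90 we may assume that the $a_k$ are
  $G$-invariant. View a nonzero $a_k$ as a series with coefficients in
  $E$. Let $v(a_k)\in\Lambda'$ be its lowest exponent and
  $\overline a_k\in E$ the corresponding coefficient. Invariance implies
  that $\overline a_k$ is an eigenvector of $G$, on which $g\in G$ acts
  by the scalar $g(v(a_k))^{-1}$. The reductions of $\psi(0)$ and
  $\psi(\infty)$ are $[\overline a_0]=P$ and $[\overline a_d]$.

  Suppose $[\overline a_d]\neq P$. Consider the Newton polygon of the
  points $(k,v(a_k))$, formed in $\Q\times(\Lambda\otimes\Q)$. It has
  two consecutive vertices, with abscissas $i<j$, such that
  $[\overline a_i]=P\neq[\overline a_j]$. Let $-\delta$ be the slope of
  the edge joining them, and let $J$ be the set of indices $k$ for which
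  $(k,v(a_k))$ lies on this edge. Thus $J$ is the set where
  $v(a_k)+k\delta$ is minimal. Adjoin further roots of $x$ and $y$ to
  $L'$, and substitute for $\tau$ the product of a new variable $\sigma$
  and the monomial of value $\delta$. Scaling $a(\tau)$ and taking
  residues in the equations of $W$, we see that
  \[
    \sigma\longmapsto\Bigl[\sum_{k\in J}\overline a_k\sigma^{k-i}\Bigr]
  \]
  maps $\PP^1_\C$ into $W$. This map takes the values $P$ at $0$ and
  $[\overline a_j]$ at $\infty$, so its image is a rational curve
  through $P$.

  The differences $v(a_k)-v(a_i)$ for $k\in J$ lie in the cyclic group
  $\Lambda'\cap\Z\delta$. As $\Lambda'/\Lambda$ is not cyclic, some
  $g\neq1$ in $G$ is trivial on this group. Then $g$ acts by the same
  scalar on all $\overline a_k$ with $k\in J$. It therefore fixes the
  curve pointwise, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~B]
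  In case (a), let $W$ be the conic bundle $a^2-b^2=fc^2$, take $m=2$,
  and let the two factors of $G$ multiply $c$ and $b$. Let
  $\Delta\subset W$ be the curve $a=b=0$. In case (b), let $W$ be the
  quartic $X_0^4+X_1^4=h$, take $m=4$, and let the two factors of $G$
  multiply $X_0$ and $X_1$. Let $\Delta\subset W$ be the curve
  $X_0=X_1=0$. In both cases $W$ is smooth, its twist is $X$, and
  $\Delta\subset W^G$ is a smooth curve of positive genus.

  The group $G$ contains three involutions. The connected components of
  their fixed loci that contain $\Delta$ are $\Delta$ itself and two
  surfaces. In case (a) these surfaces are $\{a=0\}$ and $\{b=0\}$,
  which are double planes branched along a smooth sextic. In case (b)
  they are the smooth quartics $\{X_0=0\}$ and $\{X_1=0\}$. They are K3
  surfaces, hence not uniruled, so they contain at most countably many
  rational curves. Each such curve meets $\Delta$ in finitely many
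  points. Thus the set $\Sigma\subset\Delta(\C)$ of points lying on one
  of these curves is countable.

  Every nontrivial element of $G$ has a power which is an involution.
  Consequently every $P\in\Delta(\C)\setminus\Sigma$ satisfies the
  hypothesis of Proposition~\ref{prop:R}. The corresponding
  $\C(x,y)$-points of $X$ are pairwise not $R$-equivalent over $L$, and
  a fortiori over $F$. There are uncountably many of them.
\end{proof}

\end{document}
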